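\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ql}{\mathbb{Q}_{\ell}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Image}{\mathrm{Im}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Spec}{\mathrm{Spec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title[Mixed motives and prime fields]{A note on the reduction of the conjectures on mixed motives to prime fields}
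\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the motivic $t$-structure exists over a field if and only if it exists over the prime field. In positive characteristic, its existence over any given field is equivalent to the conjectures of Beilinson and Parshin over finite fields. The same reduction is obtained for Voevodsky's smash-nilpotence conjecture, and for the Bloch--Beilinson--Murre conjecture taken together with the standard conjecture $D$.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $K$ is a field of characteristic $p\geq 0$, $k\subseteq K$ is its prime field and $\ell$ is a prime invertible in $K$. Chow groups and motives have rational coefficients. We denote by $\DM(K)$ Voevodsky's rigid tensor triangulated category of geometric motives and by $\un$ its unit. For a smooth $K$-variety $X$, let $h(X)$ be the dual of its motive, so that
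$$\Hom(\un,h(X)(n)[i])=H^i_{\mathcal M}(X,\Q(n)).$$
A \emph{Chow motive} is a direct summand of some $h(X)(n)[2n]$ with $X$ smooth, projective and equidimensional. Chow motives are stable under sums, tensor products and duals. We write $H(N)=\bigoplus_i H^i(N)$ for the $\ell$-adic cohomology of $N\in\DM(K)$. Thus $H^i(h(X))=H^i(X_{\overline K},\Ql)$.

\subsection{Conjectures}
We are concerned with the following conjectures of Grothendieck, Bloch, Beilinson, Murre and Voevodsky (\cite{BeiHeight}, \cite{Murre}, \cite{Voe}, \cite[Chapters 5, 11 and 21]{AndreBook}).

\begin{conjecture}\label{conj}
For every field $K$ the following hold.
\begin{itemize}
\item $D(K)$: Homological and numerical equivalence agree on smooth projective $K$-varieties.
\item $N(K)$: Every endomorphism $f$ of a Chow motive with $H(f)=0$ is nilpotent.
\item $V(K)$: Every numerically trivial cycle on a smooth projective $K$-variety has a vanishing external power in the Chow group.
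\item $M(K)$: Every smooth projective equidimensional $K$-variety $X$ has a Chow--K\"unneth decomposition $h(X)=\bigoplus_i h^i(X)$, that is, one in which $H(h^i(X))$ sits in degree $i$. For any such decomposition, the summand
$$CH^n_i(X):=\Hom(\un,h^i(X)(n)[2n])\subseteq CH^n(X)$$
vanishes unless $n\leq i\leq 2n$, and it injects into cohomology for $i=2n$. The filtration by the subgroups $\bigoplus_{i\leq m}CH^n_i(X)$ does not depend on the decomposition.
\item $t(K)$: The subcategories
$$\DM^{\leq 0}:=\{N: H^i(N)=0\text{ for }i>0\},\qquad \DM^{\geq 0}:=\{N: H^i(N)=0\text{ for }i<0\}$$
form a $t$-structure on $\DM(K)$.
\item $MM(K)$: $t(K)$ holds and, for all $A,B$ in the heart $\mathcal M(K)$ and all $i$, the map $\Ext^i_{\mathcal M(K)}(A,B)\rightarrow \Hom(A,B[i])$ is bijective. In other words, $\DM(K)\simeq D^b(\mathcal M(K))$.
\end{itemize}
\end{conjecture}

Conjecture $t(K)$ is the existence of the motivic $t$-structure (see \cite[1.2--1.3]{BeiRemarks}), and $\mathcal M(K)$ is then the Tannakian category of mixed motives. Murre's conjecture $M(K)$ is equivalent to the existence of the Bloch--Beilinson filtration (\cite[Section 5]{JanSheaves}). Under $D(K)$, conjecture $N(K)$ is equivalent to the finite dimensionality conjecture of Kimura and O'Sullivan (see \cite{JanFinite}).

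None of these statements is established over any field. The $t$-structure has been constructed on some subcategories, such as mixed Tate motives over number fields (\cite{Levine}) and $1$-motives (\cite{Orgogozo}). A proof of Bloch's conjecture on complex surfaces with $p_g=0$, one of the consequences of $M(\C)$, is announced in \cite{OAI}.

\subsection{Reduction to prime fields}
\subsubsection{Main result}
Over $k$, Conjecture \ref{conj} is a statement about varieties over number fields or finite fields, whose Chow groups are expected to be finite dimensional and to carry filtrations with at most two steps. Over $\C$ the Chow groups are enormous and the filtrations must be arbitrarily long. One could therefore expect transcendental fields to carry difficulties of their own. We show that they do not.

\begin{theorem}\label{main}
Let $K$ be any field and $k$ its prime field. Each of the statements
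$$t,\qquad MM,\qquad D+M,\qquad V,\qquad D+N,\qquad D$$
holds over $K$ if and only if it holds over $k$.
\end{theorem}

Here $+$ denotes conjunction. These equivalences are unconditional; we do not prove the conjectures over $k$.

For instance, a motivic $t$-structure over $\Q$ yields one over $\C$, and with it the Bloch--Beilinson filtration and the Beilinson--Soul\'e vanishing for all complex varieties. By Bondarko's gluing theorem \cite[Theorem 3.1.4]{BonMixed}, it also follows that $t(k)$ alone gives the perverse motivic $t$-structure over every separated scheme of finite type over any field of characteristic $p$.

\subsubsection{The case of positive characteristic}
Over $\F_p$, the conjectures can be expressed through two classical statements about smooth projective varieties $X$ over finite fields of characteristic $p$. \emph{Beilinson's conjecture} says that rational and numerical equivalence agree on $X$. \emph{Parshin's conjecture} says that $K_j(X)\otimes\Q=0$ for $j>0$, that is, $H^i_{\mathcal M}(X,\Q(n))=0$ for $i\neq 2n$.

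\begin{corollary}\label{charp}
Let $K$ be any field of characteristic $p>0$.
\begin{enumerate}
\item $D(K)+M(K)$ is equivalent to Beilinson's conjecture.
\item Each of $t(K)$ and $MM(K)$ is equivalent to the conjunction of Beilinson's and Parshin's conjectures. If they hold, the cohomological dimension of $\mathcal M(K)$ is at most the transcendence degree of $K$ over $\F_p$.
\end{enumerate}
\end{corollary}

In particular these statements do not depend on $\ell$. The Tate conjecture is not among the hypotheses.

\subsubsection{The case of characteristic zero}
Over number fields one expects Abel--Jacobi maps and regulators to be injective. Together with $D(\Q)$, this is enough for all fields.

\begin{corollary}\label{char0}
Assume $D(\Q)$ and let $K$ be any field of characteristic zero.
\begin{enumerate}
\item If the Abel--Jacobi map $CH^n(X)_{\mathrm{hom}}\rightarrow J^n(X_{\C})\otimes\Q$ is injective for all $n$ and all smooth projective $\Q$-varieties $X$, then $D(K)$ and $M(K)$ hold.
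\item If the regulator $H^i_{\mathcal M}(X,\Q(n))\rightarrow H^i_{\mathrm{cont}}(X,\Ql(n))$ is injective for all $i,n$ and all such $X$, then $t(K)$ holds.
\end{enumerate}
\end{corollary}

\subsection{Earlier results}
We now describe the work closest to Theorem \ref{main}.

\subsubsection{The motivic $t$-structure}
Hanamura \cite{Hanamura} constructs the $t$-structure over a field from the standard conjectures, Murre's conjecture and a vanishing conjecture, all assumed over that same field. Conversely, Beilinson \cite{BeiRemarks} deduces from $t(K)$ the standard conjectures of Lefschetz and K\"unneth type, and all the standard conjectures if $p=0$. Bondarko \cite{BonMixed} reduces the existence of the $t$-structure over general bases to its existence over universal domains, that is, algebraically closed fields of infinite transcendence degree. Theorem \ref{main} supplies the remaining step, from universal domains to prime fields.

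\subsubsection{Characteristic zero}
For $p=0$, the assertion of Theorem \ref{main} about $D$ alone follows from Andr\'e's deformation principle \cite[Section 5]{AndreIHES}. Spreading out over $\overline\Q$ has also been used by Asakura, Green--Griffiths, Lewis and M.~Saito to define candidates for the Bloch--Beilinson filtration over $\C$; see for example \cite{Lewis}. To prove such a filtration separated one needs Abel--Jacobi injectivity for \emph{open} varieties over $\overline\Q$, which is deduced from the projective case by assuming the Hodge conjecture (\cite[Remark 5.2]{GL}). Corollary \ref{char0}(1) replaces the Hodge conjecture by $D(\Q)$, and Theorem \ref{main} makes no Hodge-theoretic assumption at all.

\subsubsection{Positive characteristic}
Geisser \cite{Geisser} shows that the conjectures of Tate and Beilinson imply Parshin's, and that Parshin's conjecture implies the Beilinson--Soul\'e vanishing for all fields of characteristic $p$. For consequences of the Tate and Beilinson conjectures over global function fields, see \cite{Broe}. Kahn \cite[Proposition 10.5.1]{Kahn} observes that Beilinson's and Parshin's conjectures give the motivic $t$-structure over the finite field itself. Ambrosi \cite{Ambrosi} carries the Tate conjecture, under a weak semisimplicity hypothesis, from finite fields to finitely generated ones. In \ref{invariant} we use his method of lifting monodromy invariant classes without resolution of singularities, which combines the degeneration of the Leray spectral sequence with alterations and weights.

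\section{Proof of Theorem \ref{main}}
We regard cycles as morphisms $z:\un\rightarrow P$ to Chow motives. Such a $z$ is numerically non-trivial exactly when it has a retraction. So $D(K)$ says that $z$ has a retraction whenever $H(z)\neq 0$. Dually, it says that every $P\rightarrow\un$ which is non-zero on cohomology has a section. Likewise, $V(K)$ says that $z$ either has a retraction or is $\otimes$-nilpotent. It implies $D(K)$, and it implies $N(K)$ because $\otimes$-nilpotent endomorphisms are nilpotent (\cite{Voe}).

We use several times that, in a triangulated category with a bounded $t$-structure, an endomorphism which vanishes on all cohomology objects is nilpotent.

\subsection{Strategy}
Conjectures $t$ and $M$ assert the existence of objects and of projectors, and such statements are hard to move from one field to another. We first restate them as properties of individual morphisms $\un\rightarrow N$. If $K$ is the function field of a $k$-variety $U$, such a morphism spreads out over $U$, and by adjunction it becomes a morphism $\un\rightarrow R$ in $\DM(k)$.

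Since $U$ is not proper, $R$ need not be a Chow motive when $N$ is one. So the conjectures on Chow motives over $k$ do not apply to it directly. We construct a Chow motive $Q$ over $k$, mapping to $R$, through which all cycles factor and whose cohomology injects into that of $R$. The conjectures are then applied to $Q$.

\subsection{Preliminary reductions}
\subsubsection{Chow motives}
Let $\DM_{w\geq m}\subseteq \DM(K)$ be the smallest class stable under extensions which contains $P[j]$ for all Chow motives $P$ and all $j\geq m$. We need the following properties of Bondarko's weight structure, whose construction rests on alterations if $p>0$.

\begin{fact}[\cite{BonWeight}, \cite{BonRes}]\label{chowweight}\leavevmode
\begin{enumerate}
\item $\Hom(P,Q[j])=0$ for Chow motives $P,Q$ and $j>0$.
\item Every object of $\DM(K)$ lies in some $\DM_{w\geq m}$.
\item $\DM_{w\geq 0}$ is stable under direct summands and contains $h(Y)(n)[2n]$ for every smooth $K$-variety $Y$.
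\item Every $R\in \DM_{w\geq 0}$ fits into a distinguished triangle $Q\rightarrow R\rightarrow C$ with $Q$ a Chow motive and $C\in\DM_{w\geq 1}$.
\end{enumerate}
\end{fact}

The references assume $K$ perfect. This is harmless, since with rational coefficients a purely inseparable extension changes neither $\DM(K)$ nor its subcategory of Chow motives.

Call a Chow motive \emph{simple} if it is simple modulo numerical equivalence. The next lemma is standard.

\begin{lemma}\label{lifting}
Assume $D(K)$ and $N(K)$, and let $v:P\rightarrow Q$ be a morphism of Chow motives.
\begin{enumerate}
\item There is a decomposition $Q=Q'\oplus Q''$ with $H(Q'')=\Image\, H(v)$.
\item If $H(v)$ is injective (resp. surjective), then $v$ has a retraction (resp. a section).
\item If $P$ and $Q$ are simple and $H(v)\neq 0$, then $v$ is an isomorphism.
\item Every Chow motive is a finite sum of simple ones, and the cohomology of a simple Chow motive sits in a single degree.
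\end{enumerate}
\end{lemma}
\begin{proof}
By $D(K)$ and Jannsen's theorem \cite{JanSS}, homological motives form a semisimple abelian category, on which $H$ is faithful and exact. Moreover, $D(K)$ implies that the K\"unneth projectors are algebraic (\cite[Chapter 5]{AndreBook}). Hence all four assertions hold for homological motives. By $N(K)$, the homologically trivial endomorphisms of a Chow motive form a nil ideal. So idempotents lift, and every lift of an automorphism is an automorphism. The assertions for Chow motives follow.
\end{proof}

\subsubsection{Two criteria}
For $N\in \DM(K)$ consider the property
\begin{equation}\tag{$*$}\label{star}
H^i(N)=0\text{ for all }i<0\quad\Longrightarrow\quad \Hom(\un,N)\rightarrow H^0(N)\text{ is injective.}
\end{equation}
Let $I(K)$ be the statement that \eqref{star} holds for all $N$, and $I_0(K)$ the statement that it holds for all Chow motives. The first criterion is a variant of arguments in \cite[Section 5]{JanSheaves}.

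\begin{lemma}\label{murre}
$D(K)+M(K)$ is equivalent to $D(K)+N(K)+I_0(K)$.
\end{lemma}
\begin{proof}
Assume $M(K)$ and let $X$ have dimension $d$. A Chow--K\"unneth decomposition of $X$ and its dual induce one of $X\times X$, for which $\Hom(h^i(X),h^j(X))$ is a summand of $CH^d_{2d-i+j}(X\times X)$. This group vanishes for $j>i$ and injects into cohomology for $j=i$. So a homologically trivial endomorphism of $h(X)$ is strictly triangular, which gives $N(K)$.

Let now $P$ be a summand of $h(X)(n)[2n]$ without cohomology in negative degrees, and put $P':=\bigoplus_{i\geq 2n}h^i(X)(n)[2n]$. The natural composite $P\rightarrow P'\rightarrow P$ is the identity on cohomology, hence invertible by $N(K)$. Thus $P$ is a summand of $P'$. Since $\Hom(\un,P')=CH^n_{2n}(X)$ injects into cohomology, $I_0(K)$ holds.

Conversely, assume $D(K)$, $N(K)$ and $I_0(K)$. Chow--K\"unneth decompositions exist by Lemma \ref{lifting}(4), and the assertions on $CH^n_i(X)$ for $i\geq 2n$ are instances of $I_0(K)$. If $\bigoplus_j \widetilde h^j(X)$ is a second decomposition, $I_0(K)$ applied to $h^i(X)^\vee\otimes \widetilde h^j(X)$ gives $\Hom(h^i(X),\widetilde h^j(X))=0$ for $j>i$. By symmetry, the two filtrations agree.

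It remains to show $CH^n_i(X)=0$ for $0\leq i<n\leq d$. Choose a smooth $i$-dimensional intersection $Y\subseteq X$ of ample hypersurfaces, using \cite{Poonen} if $K$ is finite. By the weak Lefschetz theorem, $h^i(X)\rightarrow h(Y)$ is injective on cohomology, so it has a retraction by Lemma \ref{lifting}(2). Hence $CH^n_i(X)$ embeds into $CH^n(Y)=0$.
\end{proof}

In the second criterion, the construction of the $t$-structure is of the same kind as in \cite{Hanamura} and \cite[Section 1.4]{BonMixed}.

\begin{lemma}\label{tcrit}
The following are equivalent:
\begin{enumerate}
\item $t(K)$;
\item $D(K)+N(K)+I(K)$;
\item $D(K)$ and $N(K)$ hold, and \eqref{star} holds for all shifts of Chow motives.
\end{enumerate}
\end{lemma}
\begin{proof}
$(1)\Rightarrow(2)$. The $t$-structure is bounded. An object without cohomology lies in $\DM^{\leq 0}\cap\DM^{\geq 1}$, so it is zero. Hence $H^0$ is an exact faithful tensor functor on the heart $\mathcal M(K)$. A morphism $f$ with $H(f)=0$ therefore vanishes on all cohomology objects, which gives $N(K)$. For $N\in\DM^{\geq 0}$, the group $\Hom(\un,N)=\Hom(\un,\tau_{\leq 0}N)$ injects into $H^0(N)$, which gives $I(K)$.

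To prove $D(K)$, let $z:\un\rightarrow h(X)(n)[2n]$ satisfy $H(z)\neq0$, with $X$ smooth and projective. By the Hard Lefschetz theorem and Deligne's splitting criterion, the target is the sum of its shifted cohomology objects; see \cite[1.4]{BeiRemarks}, where the characteristic is arbitrary. Projecting to the summand of degree zero, we may assume that $z:\un\rightarrow P$ is a monomorphism in $\mathcal M(K)$ with $P$ a Chow motive. Let $C$ be its cokernel. For $j\geq 1$, exterior multiplication by $z$ induces an exact sequence
$$0\rightarrow \Lambda^{j-1}C\rightarrow \Lambda^jP\rightarrow \Lambda^jC\rightarrow 0,$$
as one checks after applying $H^0$. We obtain exact sequences
$$\Hom(\Lambda^jP,\un[i])\rightarrow \Hom(\Lambda^{j-1}C,\un[i])\rightarrow \Hom(\Lambda^jC,\un[i+1]).$$
Since $\Lambda^jP$ is a Chow motive, the left-hand group vanishes for $i>0$ by Fact \ref{chowweight}(1). Also $\Lambda^jC=0$ for $j>\dim H^0(C)$. By descending induction on $j$, we get $\Hom(\Lambda^jC,\un[i])=0$ for all $j$ and all $i>0$. In particular $\Hom(C,\un[1])=0$, so $z$ has a retraction.

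$(2)\Rightarrow(3)$ is trivial.

$(3)\Rightarrow(1)$. Let $\mathcal S$ be the class of objects $S[i]$, where $S$ is a simple Chow motive with cohomology in degree $i$. Take $A=S[i]$ and $B=S'[j]$ in $\mathcal S$. We claim that
\begin{enumerate}
\item[(a)] $\Hom(A,B[m])=0$ for $m<0$;
\item[(b)] every non-zero $f:A\rightarrow B$ is an isomorphism.
\end{enumerate}
Indeed, $A^\vee\otimes B[m]$ is a shifted Chow motive with cohomology in degree $-m$. So \eqref{star} gives (a), and it gives $H(f)\neq 0$ in (b). Over a finitely generated field of definition of $f$, the Galois modules $H^0(A)$ and $H^0(B)$ are pure of weights $i$ and $j$ (\cite{Weil2}). Hence $i=j$, and (b) follows from Lemma \ref{lifting}(3).

Write $\ast$ for the associative operation of forming extensions (\cite[1.3.9--1.3.10]{BBD}). By Fact \ref{chowweight}(2) and Lemma \ref{lifting}(4), every non-zero $N\in\DM(K)$ lies in some
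$$A_1[n_1]\ast\dots\ast A_r[n_r],\qquad A_j\in\mathcal S.$$
Choose $r$ minimal. Suppose that $n_j<n_{j+1}$, and let $E\in A_j[n_j]\ast A_{j+1}[n_{j+1}]$ be the extension which occurs in $N$. By (a) and (b), its connecting morphism $A_{j+1}[n_{j+1}]\rightarrow A_j[n_j+1]$ is zero or invertible. In the second case $E=0$, against minimality. So $E$ is split and the two factors can be exchanged. After finitely many exchanges we have $n_1\geq\dots\geq n_r$.

For such an expression, all connecting maps on $H$ vanish for degree reasons. Thus $H^i(N)\neq 0$ exactly when $i$ is one of the $-n_j$. It follows that $N\in\DM^{\leq 0}$ if and only if all $n_j\geq 0$, and $N\in \DM^{\geq 1}$ if and only if all $n_j<0$. Now (a) gives $\Hom(\DM^{\leq 0},\DM^{\geq 1})=0$, and cutting the expression where the $n_j$ become negative gives the truncation triangle of $N$.
\end{proof}

\subsubsection{Effaceability}\label{efface}
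Assume $t(K)$, and let $A,B\in\mathcal M(K)$ and $i>0$. A morphism $x:A\rightarrow B[i]$ is \emph{effaceable} if it is killed by some monomorphism $B\rightarrow B'$ in $\mathcal M(K)$. By \cite[Proposition 3.1.16]{BBD}, $MM(K)$ holds if and only if all such $x$ are effaceable.

A pushout of a monomorphism is a monomorphism. So if $x$ is effaceable, then so is $g[i]\circ x$ for every $g:B\rightarrow B_1$ in $\mathcal M(K)$. Moreover, $x$ is obtained from the corresponding morphism $\un\rightarrow A^\vee\otimes B[i]$ by tensoring with $A$ and composing with the evaluation. As the tensor product is exact on $\mathcal M(K)$, it is enough to test effaceability for $A=\un$.

\subsubsection{Change of base field}
For a separated scheme $U$ of finite type over a field, let $\DM(U)$ be the idempotent complete tensor triangulated category of constructible Beilinson motives. For the spectrum of a field, it agrees with Voevodsky's category.

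\begin{fact}[{\cite[Sections 14--16]{CDbook}, \cite[Section 7.2]{CDetale}, \cite{Ayoub}}]\label{six}
Let $F$ be a finitely generated extension of $k$ and $\pi:U\rightarrow \Spec(F)$ a separated morphism of finite type.
\begin{enumerate}
\item The categories $\DM(U)$ carry the six operations, and the $\ell$-adic realization $r:\DM(U)\rightarrow D^b_c(U,\Ql)$ commutes with them. In particular, for $\mathcal N\in\DM(U)$, the object $\Gamma\mathcal N:=\pi_*\mathcal N$ lies in $\DM(F)$, and there are identifications, compatible with $r$,
$$\Hom(\un,\Gamma\mathcal N)=\Hom(\un_U,\mathcal N),\qquad H^i(\Gamma\mathcal N)=H^i(U_{\overline F},r\mathcal N).$$
\item If $U$ is integral with function field $L$, then $\DM(L)$ is the $2$-colimit of the $\DM(U')$ over the dense open $U'\subseteq U$. Similarly, $\DM(K)$ is the $2$-colimit of the $\DM(L)$ over the finitely generated subfields $L\subseteq K$.
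\end{enumerate}
\end{fact}

Whenever we extend a motive $N$ over $L$ to some $\mathcal N\in\DM(U)$, we shrink $U$ so that it is affine and the cohomology sheaves $\mathcal H^i(r\mathcal N)$ are lisse. Their geometric generic stalks are the $H^i(N)$. If $F=k$, we also take $U$ smooth and we choose a closed point $s\in U$. Restriction to $s$ followed by the normalized trace gives a retraction
$$\rho:h(U)\rightarrow h(s)\rightarrow\un$$
of the unit $\un\rightarrow h(U)=\Gamma\un_U$.

\begin{lemma}\label{descent}
If one of $D,N,V,I_0,I,t,MM$ holds over $K$, then it holds over $k$.
\end{lemma}
\begin{proof}
For $A,B\in\DM(k)$ and $U$ as above, $\rho$ induces a retraction of
$$\Hom(A,B)\rightarrow\Hom(\pi^*A,\pi^*B)=\Hom(A,B\otimes h(U))$$
which is natural in $A$ and $B$. By Fact \ref{six}(2), it follows that $\DM(k)\rightarrow\DM(K)$ is faithful, and that a morphism of $\DM(k)$ with a retraction over $K$ has one over $k$. Since base change preserves $H$, this settles the first five statements. Then Lemma \ref{tcrit} settles $t$.

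Assume $MM(K)$, and let $x:\un\rightarrow B[i]$ with $B\in\mathcal M(k)$ and $i>0$. A monomorphism killing $x$ over $K$ spreads out to a morphism $\pi^*B\rightarrow\mathcal B'$ which kills $\pi^*x$ and realizes to an injection of lisse sheaves. Restrict it to $s$ and push forward to $\Spec(k)$. By adjunction we get a monomorphism of $\mathcal M(k)$ with source $B$ which kills $x$.
\end{proof}

What remains is the opposite direction, which is the content of the next proposition.

\begin{proposition}\label{key}
Assume that $K$ is finitely generated over $k$.
\begin{enumerate}
\item $I(k)$ implies $I(K)$.
\item $D(k)$ implies $D(K)$.
\item $D(k)+N(k)$ implies $N(K)$.
\item $D(k)+N(k)+I_0(k)$ implies $I_0(K)$.
\item $V(k)$ implies $V(K)$.
\item If $t$ holds over all subfields of $K$, then $MM(k)$ implies $MM(K)$.
\end{enumerate}
\end{proposition}

Let us first deduce Theorem \ref{main} from it. Let $K$ be arbitrary. Each of $D,N,V,I_0,I$ is a statement about one morphism at a time. This morphism is defined over a finitely generated subfield, over which it satisfies the same hypotheses, and the conclusion is preserved by base change. So (1)--(5) hold for every $K$. Together with Lemma \ref{descent}, they show that each of
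$$D,\qquad D+N,\qquad V,\qquad D+N+I_0,\qquad D+N+I$$
holds over $K$ if and only if it holds over $k$. By Lemmas \ref{murre} and \ref{tcrit}, the last two are $D+M$ and $t$.

Finally, assume $MM(k)$. We now know that $t$ holds over all extensions of $k$, so (6) gives $MM$ over all finitely generated ones. Effaceability also concerns one morphism at a time, hence $MM(K)$ holds. The converse is in Lemma \ref{descent}. \qed

\subsection{Proof of Proposition \ref{key}}
Write $K$ as the function field of a smooth connected affine $k$-variety $\pi:U\rightarrow\Spec(k)$, which we shrink freely, and put $\overline U:=U_{\overline k}$.

\subsubsection{Spreading out}\label{spread}
Let $N\in\DM(K)$ have no cohomology in negative degrees, and let $z:\un\rightarrow N$ satisfy $H(z)=0$. Extend it to $z:\un_U\rightarrow \mathcal N$, with adjoint $x:\un\rightarrow\Gamma\mathcal N$. The lisse sheaves $\mathcal H^i(r\mathcal N)$ vanish for $i<0$. Hence $H^i(\Gamma\mathcal N)=0$ for $i<0$, and $H^0(\Gamma\mathcal N)=H^0(\overline U,\mathcal H^0(r\mathcal N))$. The class of $x$ in this group comes from a section of $\mathcal H^0(r\mathcal N)$ over the connected scheme $U$ whose generic stalk is zero. Therefore
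\begin{equation}\label{connective}
H^i(\Gamma\mathcal N)=0\ \text{ for }i<0,\qquad\text{and}\qquad H(x)=0.
\end{equation}
Under $I(k)$ we get $x=0$, hence $z=0$. This proves (1).

A Chow motive $P$ over $K$ extends to a direct summand $\mathcal P$ of $f_*\un_{\mathcal X}(n)[2n]$, with $f:\mathcal X\rightarrow U$ smooth and projective of pure relative dimension. We call such objects \emph{smooth Chow motives} over $U$. By relative Poincar\'e duality and the K\"unneth formula, they are dualizable and stable under duals and tensor products. Since $\Gamma\mathcal P$ is a summand of $h(\mathcal X)(n)[2n]$ and $\mathcal X$ is smooth over $k$, Fact \ref{chowweight}(3) shows that $\Gamma\mathcal P\in\DM_{w\geq 0}$.

\subsubsection{Weights}
The next lemma produces the Chow motive announced in the strategy. Its second part is related to the minimal weight filtrations of Wildeshaus \cite{Wildeshaus}. For $k=\Q$, weights of Galois representations are measured by the Frobenius elements at almost all primes.

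\begin{lemma}\label{cover}
Let $R\in\DM(k)$ lie in $\DM_{w\geq 0}$. There are a Chow motive $Q$ and a morphism $u:Q\rightarrow R$ such that
\begin{enumerate}
\item[(a)] every morphism from a Chow motive to $R$ factors through $u$;
\item[(b)] for every $i$, the cokernel of $H^i(u)$ has weights $>i$.
\end{enumerate}
If $D(k)$ and $N(k)$ hold, one can require in addition that
\begin{enumerate}
\item[(c)] $H(u)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Corollaire 3.3.9]{Weil2}, $H^i(P)$ is pure of weight $i$ for every Chow motive $P$. So $H^i$ of an object of $\DM_{w\geq m}$ has weights $\geq i+m$. Take a triangle $Q\xrightarrow{u}R\rightarrow C$ as in Fact \ref{chowweight}(4). By Fact \ref{chowweight}(1), there is no non-zero morphism from a Chow motive to $C$, which gives (a). The cokernel of $H^i(u)$ embeds into $H^i(C)$, which gives (b).

Apply this to $C[-1]\in\DM_{w\geq 0}$ to obtain $u_1:Q_1\rightarrow C[-1]$, and let $v:Q_1\rightarrow Q$ be its composite with $C[-1]\rightarrow Q$. Then $uv=0$. The group $\Ker\, H^i(u)/\Image\, H^i(v)$ is a quotient of the cokernel of $H^i(u_1)$, so it has weights $>i$. It is also a subquotient of $H^i(Q)$, which is pure of weight $i$. Hence it is zero, that is,
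$$\Image\, H(v)=\Ker\, H(u).$$

Assume $D(k)$ and $N(k)$. By Lemma \ref{lifting}(1), $Q=Q'\oplus Q''$ with $H(Q'')=\Ker\, H(u)$. So $u':=u|_{Q'}$ is injective on cohomology. The morphism $Q'\oplus Q_1\rightarrow Q$ given by the inclusion and by $v$ is surjective on cohomology. By Lemma \ref{lifting}(2) it has a section $(\sigma,\sigma_1)$. Then $u=u'\sigma+uv\sigma_1=u'\sigma$, so $u'$ still satisfies (a) and (b).
\end{proof}

\subsubsection{Invariant cycles}\label{invariant}
To prove (2) we use two theorems of Deligne. For a smooth projective morphism, the Leray spectral sequence degenerates and the geometric monodromy is semisimple. Passing to direct summands gives the following.

\begin{fact}[{\cite{Del68}, \cite[3.4.13 and 4.1.1]{Weil2}}]\label{deligne}
Let $\mathcal P$ be a smooth Chow motive over $U$. The edge map $H^0(\overline U,r\mathcal P)\rightarrow H^0(\overline U,\mathcal H^0(r\mathcal P))$ is surjective, and the lisse sheaf $\mathcal H^0(r\mathcal P)$ is semisimple on $\overline U$.
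\end{fact}

Let $z:\un\rightarrow P$ be a morphism to a Chow motive over $K$ with $H(z)\neq 0$, and extend it to $z:\un_U\rightarrow\mathcal P$. Its transpose $z^\vee:\mathcal P^\vee\rightarrow\un_U$ induces a surjection of lisse sheaves $\mathcal H^0(r\mathcal P^\vee)\rightarrow \Ql$, which splits on $\overline U$ by Fact \ref{deligne}. Consider
$$\lambda:=\rho\circ\Gamma(z^\vee):\Gamma\mathcal P^\vee\rightarrow h(U)\rightarrow\un.$$
The map $H^0(\lambda)$ is the composite of the three surjections
$$H^0(\overline U,r\mathcal P^\vee)\rightarrow H^0(\overline U,\mathcal H^0(r\mathcal P^\vee))\rightarrow H^0(\overline U,\Ql)\rightarrow\Ql.$$
Choose $u:Q\rightarrow\Gamma\mathcal P^\vee$ satisfying (a) and (b) of Lemma \ref{cover}. As $\Ql$ has weight $0$, it is not a quotient of the cokernel of $H^0(u)$. Hence $H(\lambda u)\neq 0$, and $D(k)$ provides $y:\un\rightarrow Q$ with $\lambda uy=1$.

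Let $w:\un_U\rightarrow\mathcal P^\vee$ be adjoint to $uy$. The element $z^\vee w\in\End(\un_U)=\Q$ is adjoint to $\Gamma(z^\vee)uy$, whose composite with $\rho$ is $1$. So $z^\vee w=1$, and $w^\vee$ is a retraction of $z$. This proves (2).

\subsubsection{Using the conjectures over the prime field}
In (3), (4) and (5), both $D(k)$ and $N(k)$ hold. So every $u$ below is chosen to satisfy (a) and (c) of Lemma \ref{cover}.

\smallskip
\emph{Proof of (3).} Let $f$ be an endomorphism of a Chow motive $P$ over $K$ with $H(f)=0$, and extend it to $\mathcal P$. Then $r(f)$ vanishes on the lisse sheaves $\mathcal H^i(r\mathcal P)$, so some power $g=f^a$ satisfies $r(g)=0$. Put
$$R:=\Gamma(\mathcal P^\vee\otimes\mathcal P),\qquad \varphi:=\Gamma(\mathrm{id}\otimes g)\in\End(R).$$
Then $H(\varphi)=0$. Under the identification $\Hom(\un,R)=\End(\mathcal P)$, the endomorphism $\varphi$ acts as composition with $g$.

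Choose $u:Q\rightarrow R$. By (a), there is $\psi\in\End(Q)$ with $\varphi u=u\psi$, and there is $y:\un\rightarrow Q$ such that $uy$ corresponds to $\mathrm{id}_{\mathcal P}$. By (c), $H(\psi)=0$, so $N(k)$ gives $\psi^b=0$ for some $b$. Now $g^b$ corresponds to $\varphi^buy=u\psi^by=0$. Hence $f^{ab}=0$.

\smallskip
\emph{Proof of (4).} In \ref{spread}, take $N$ to be a Chow motive and $\mathcal N$ a smooth Chow motive. Choose $u:Q\rightarrow\Gamma\mathcal N$ and write $x=uy$. By \eqref{connective} and (c), the Chow motive $Q$ has no cohomology in negative degrees and $H(y)=0$. So $I_0(k)$ gives $y=0$, hence $z=0$.

\smallskip
\emph{Proof of (5).} Let $z:\un\rightarrow P$ be numerically trivial over $K$. By (2), $H(z)=0$. Extend it to $z:\un_U\rightarrow\mathcal P$. The morphism $r(z):\Ql\rightarrow r\mathcal P$ vanishes on $\mathcal H^0$, so it factors through $\tau_{\leq -1}r\mathcal P$. Hence $r(z^{\otimes a})$ factors through a complex concentrated in degrees $\leq -a$. For $a>\dim U$, such a complex has no $H^0$ on the affine scheme $\overline U$, by Artin's vanishing theorem.

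Fix such an $a$. The adjoint $x:\un\rightarrow \Gamma(\mathcal P^{\otimes a})$ of $z^{\otimes a}$ then satisfies $H(x)=0$. Choose $u:Q\rightarrow\Gamma(\mathcal P^{\otimes a})$ and write $x=uy$. By (c), $H(y)=0$, so $V(k)$ gives $y^{\otimes b}=0$ for some $b$. By adjunction, $z^{\otimes a}$ factors through $\pi^*y:\un_U\rightarrow\pi^*Q$. Hence $z^{\otimes ab}=0$.

\subsubsection{Extension groups}
We prove (6) by induction on the transcendence degree of $K$, adapting the way Beilinson \cite{BeiPerverse} and Nori \cite{Nori} efface the cohomology of sheaves along curves. Let $x:\un\rightarrow B[i]$ with $B\in\mathcal M(K)$ and $i>0$. We use the remarks of \ref{efface}, and the exactness of base change between the hearts.

If $K$ is finite over $k$, then $\Gamma B\in\mathcal M(k)$, and the adjoint $\un\rightarrow\Gamma B[i]$ of $x$ is effaceable. Since $x$ is the composite of its base change with the counit $(\Gamma B)_K\rightarrow B$, it is effaceable too.

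Otherwise, choose a subfield $F\subseteq K$ over which $K$ has transcendence degree one. Let now $\pi:C\rightarrow\Spec(F)$ be an integral affine curve with function field $K$, and $\Gamma=\pi_*$. After shrinking $C$, the morphism $x$ extends to $\un_C\rightarrow\mathcal B[i]$ with $r\mathcal B$ a lisse sheaf in degree zero. Choose a closed point $\iota:c\rightarrow C$, put $B_c:=\Gamma(\iota_*\iota^*\mathcal B)\in\mathcal M(F)$, and form a distinguished triangle
$$E\rightarrow\Gamma\mathcal B\rightarrow B_c.$$
The cohomology of $\Gamma\mathcal B$ sits in degrees $0$ and $1$. The map $H^0(\Gamma\mathcal B)\rightarrow H^0(B_c)$ is injective, because $r\mathcal B$ is lisse and $c_{\overline F}$ meets every connected component of $C_{\overline F}$. Hence $E[1]\in\mathcal M(F)$.

Let $\mathcal B'$ be a cone of the adjoint morphism $\pi^*E\rightarrow\mathcal B$. Its generic fibre $B'$ is an extension of $E[1]_K$ by $B$, so $m:B\rightarrow B'$ is a monomorphism in $\mathcal M(K)$. The composite $E\rightarrow\Gamma\mathcal B\rightarrow\Gamma\mathcal B'$ is adjoint to zero. Therefore $\Gamma\mathcal B\rightarrow\Gamma\mathcal B'$ factors through a morphism $B_c\rightarrow\Gamma\mathcal B'$. Let $g:(B_c)_K\rightarrow B'$ be the generic fibre of its adjoint. Then
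$$m[i]\circ x=g[i]\circ (x_c)_K,$$
where $x_c:\un\rightarrow B_c[i]$ is the restriction of $x$ to $c$. By induction $x_c$ is effaceable, hence so is $m[i]\circ x$. As $m$ is a monomorphism, $x$ is effaceable. Proposition \ref{key} is proved. \qed

\section{Proofs of the corollaries}

\subsection{Proof of Corollary \ref{charp}}
By Theorem \ref{main}, it is enough to prove the equivalences for $K=\F_p$, where the arguments follow \cite{Soule}, \cite{Geisser} and \cite{Kahn}.

Beilinson's conjecture gives $D(\F_p)$ and makes $H$ faithful on Chow motives. So $N(\F_p)$ and $I_0(\F_p)$ hold, and $M(\F_p)$ follows from Lemma \ref{murre}. If Parshin's conjecture holds as well, then $\Hom(\un,P[j])=0$ for every Chow motive $P$ and every $j\neq 0$, and Lemma \ref{tcrit} gives $t(\F_p)$.

Conversely, each of $D+M$ and $t$ implies $D+N+I_0$, so assume the latter over $\F_p$. Let $X$ be smooth, projective and equidimensional over $\F_p$, and choose a Chow--K\"unneth decomposition. The Frobenius $\phi$ of $X$ is central in $\End(h(X))$ and acts on $H^j_{\mathcal M}(X,\Q(n))$ by $p^n$ (\cite{Soule}, \cite{Geisser}). Its characteristic polynomial $\chi_i$ on $H^i(h(X))$ has integer coefficients and roots of absolute value $p^{i/2}$. By $N(\F_p)$, the endomorphism $\chi_i(\phi)$ of $h^i(X)$ is nilpotent. Since $\chi_i(p^n)\neq 0$ for $i\neq 2n$, we get
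$$H^j_{\mathcal M}(X,\Q(n))=\Hom(\un,h^{2n}(X)(n)[j]).$$
The motive on the right has its cohomology in degree $2n-j$. For $j=2n$, $I_0(\F_p)$ and $D(\F_p)$ give Beilinson's conjecture. Under $t(\F_p)$ we also have $I(\F_p)$, so the group vanishes for $j<2n$. It always vanishes for $j>2n$, so Parshin's conjecture holds.

Finally, assume both conjectures. Chow motives over $\F_p$ then form a semisimple category, and there are no non-zero morphisms $P\rightarrow Q[j]$ between them for $j\neq0$. By Fact \ref{chowweight}(2), every $R\in\DM(\F_p)$ is therefore a sum of shifted Chow motives. Hence $\Hom(\un,R)\rightarrow H^0(R)$ is injective for all $R$.

Let $K$ be arbitrary, let $A,B\in\mathcal M(K)$, and let $i$ exceed the transcendence degree of $K$. A morphism $\un\rightarrow A^\vee\otimes B[i]$ spreads out to $\un_U\rightarrow\mathcal N[i]$, where $U$ is affine of dimension $<i$ over $\F_p$ and $r\mathcal N$ is a sheaf in degree zero. By Artin's vanishing theorem, $H^i(\Gamma\mathcal N)=0$, so the morphism is zero. Thus $\Hom(A,B[i])=0$. For $K=\F_p$ this proves $MM(\F_p)$ by \ref{efface}. Then $MM(K)$ holds for every $K$, and the same vanishing bounds the cohomological dimension of $\mathcal M(K)$. \qed

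\subsection{Proof of Corollary \ref{char0}}
Again we may take $K=\Q$.

(1) The Abel--Jacobi map commutes with correspondences. So, for every Chow motive $P$, it embeds the homologically trivial part of $\Hom(\un,P)$ into the rational intermediate Jacobian of the Betti cohomology of $P$ in degree $-1$, functorially in $P$. If $H^{-1}(P)=0$, this Jacobian is zero, which gives $I_0(\Q)$. If $f\in\End(P)$ satisfies $H(f)=0$, then $\mathrm{id}\otimes f$ acts by zero on the Jacobian of $P^\vee\otimes P$. It sends the class of $f$ to that of $f^2$, so $f^2=0$. This gives $N(\Q)$, and Lemma \ref{murre} applies.

(2) The hypothesis says that $r:\DM(\Q)\rightarrow D^b_c(\Spec(\Q),\Ql)$ is faithful on shifts of Chow motives. In the target, an endomorphism which vanishes on cohomology is nilpotent, and $\Hom(\Ql,E)$ injects into $H^0(E)$ for every complex $E$ concentrated in degrees $\geq 0$. Hence $N(\Q)$ holds, and \eqref{star} holds for all shifts of Chow motives. Lemma \ref{tcrit} gives $t(\Q)$. \qed

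\begin{thebibliography}{BBD82}
\bibitem[Amb18]{Ambrosi} E. Ambrosi, A note on the behaviour of the Tate conjecture under finitely generated field extensions, Pure Appl. Math. Q. 14, p. 515--527, 2018.
\bibitem[And96]{AndreIHES} Y. Andr\'e, Pour une th\'eorie inconditionnelle des motifs, Publ. Math. IH\'ES 83, p. 5--49, 1996.
\bibitem[And04]{AndreBook} Y. Andr\'e, Une introduction aux motifs, Panoramas et Synth\`eses 17, S.M.F., 2004.
\bibitem[Ayo14]{Ayoub} J. Ayoub, La r\'ealisation \'etale et les op\'erations de Grothendieck, Ann. Sci. \'Ec. Norm. Sup\'er. 47, p. 1--145, 2014.
\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, Ast\'erisque 100, 1982.
\bibitem[Bei87a]{BeiHeight} A. Beilinson, Height pairing between algebraic cycles, Lecture Notes in Math. 1289, p. 1--26, 1987.
\bibitem[Bei87b]{BeiPerverse} A. Beilinson, On the derived category of perverse sheaves, Lecture Notes in Math. 1289, p. 27--41, 1987.
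\bibitem[Bei10]{BeiRemarks} A. Beilinson, Remarks on Grothendieck's standard conjectures, arXiv:1006.1116.
\bibitem[Bon10]{BonWeight} M. Bondarko, Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), J. K-Theory 6, p. 387--504, 2010.
\bibitem[Bon11]{BonRes} M. Bondarko, $\mathbb Z[1/p]$-motivic resolution of singularities, Compos. Math. 147, p. 1434--1446, 2011.
\bibitem[Bon15]{BonMixed} M. Bondarko, Mixed motivic sheaves (and weights for them) exist if `ordinary' mixed motives do, Compos. Math. 151, p. 917--956, 2015; arXiv:1105.0420.
\bibitem[Bro25]{Broe} M. Broe, The Beilinson--Bloch conjecture for some non-isotrivial varieties over global function fields, arXiv:2509.03602.
\bibitem[CD16]{CDetale} D.-C. Cisinski and F. D\'eglise, \'Etale motives, Compos. Math. 152, p. 556--666, 2016.
\bibitem[CD19]{CDbook} D.-C. Cisinski and F. D\'eglise, Triangulated categories of mixed motives, Springer Monographs in Mathematics, 2019.
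\bibitem[Del68]{Del68} P. Deligne, Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales, Publ. Math. IH\'ES 35, p. 107--126, 1968.
\bibitem[Del80]{Weil2} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52, p. 137--252, 1980.
\bibitem[Gei98]{Geisser} T. Geisser, Tate's conjecture, algebraic cycles and rational $K$-theory in characteristic $p$, K-Theory 13, p. 109--122, 1998.
\bibitem[GL17]{GL} S. Goswami and J. Lewis, The business of height pairings, arXiv:1702.05861.
\bibitem[Han99]{Hanamura} M. Hanamura, Mixed motives and algebraic cycles III, Math. Res. Lett. 6, p. 61--82, 1999.
\bibitem[Jan92]{JanSS} U. Jannsen, Motives, numerical equivalence, and semi-simplicity, Invent. Math. 107, p. 447--452, 1992.
\bibitem[Jan94]{JanSheaves} U. Jannsen, Motivic sheaves and filtrations on Chow groups, Proc. Sympos. Pure Math. 55, Part 1, p. 245--302, 1994.
\bibitem[Jan07]{JanFinite} U. Jannsen, On finite-dimensional motives and Murre's conjecture, in Algebraic cycles and motives, Vol. 2, Cambridge Univ. Press, 2007.
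\bibitem[Kah12]{Kahn} B. Kahn, The full faithfulness conjectures in characteristic $p$, arXiv:1209.4322.
\bibitem[Lev93]{Levine} M. Levine, Tate motives and the vanishing conjectures for algebraic $K$-theory, in Algebraic $K$-theory and algebraic topology, Kluwer, p. 167--188, 1993.
\bibitem[Lew01]{Lewis} J. Lewis, A filtration on the Chow groups of a complex projective variety, Compos. Math. 128, p. 299--322, 2001.
\bibitem[Mur93]{Murre} J. Murre, On a conjectural filtration on the Chow groups of an algebraic variety I, Indag. Math. 4, p. 177--188, 1993.
\bibitem[Nor02]{Nori} M. Nori, Constructible sheaves, in Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res., p. 471--491, 2002.
\bibitem[Ope26]{OAI} OpenAI, Bloch's conjecture for surfaces with $p_g=0$, preprint, github.com/openai/math, 2026.
\bibitem[Org04]{Orgogozo} F. Orgogozo, Isomotifs de dimension inf\'erieure ou \'egale \`a un, Manuscripta Math. 115, p. 339--360, 2004.
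\bibitem[Poo04]{Poonen} B. Poonen, Bertini theorems over finite fields, Ann. of Math. 160, p. 1099--1127, 2004.
\bibitem[Sou84]{Soule} C. Soul\'e, Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini, Math. Ann. 268, p. 317--345, 1984.
\bibitem[Voe95]{Voe} V. Voevodsky, A nilpotence theorem for cycles algebraically equivalent to zero, Int. Math. Res. Not. 4, p. 187--198, 1995.
\bibitem[Wil15]{Wildeshaus} J. Wildeshaus, On the interior motive of certain Shimura varieties: the case of Picard surfaces, Manuscripta Math. 148, p. 351--377, 2015.
\end{thebibliography}
\end{document}
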